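\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}
\newcommand{\OPT}{\mbox{\textsc{opt}}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Selfish machines are harder to schedule}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On $m$ related machines with private speeds, truthful mechanisms are known to
approximate the standard scheduling objectives as well as ordinary algorithms
do. We show that this fails under public side constraints, even though an
optimal schedule can still be implemented truthfully in exponential time.

For machine covering, we give a class of instances that has an efficient
polynomial time approximation scheme, but on which every deterministic truthful
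polynomial-time mechanism has ratio $2^{m^{\Omega(1)}}$. Randomized mechanisms
lose a factor $\Omega(m^{1-\delta})$, even if they only have to be Bayesian
incentive compatible for a known prior with two speeds per machine. For such
priors the exponent is optimal. For the makespan, the exponential bound holds
for all universally truthful mechanisms. These lower bounds assume the
worst-case hardness of lattice problems.

Assuming only $\mathrm{P}\neq\mathrm{NP}$, we also obtain a gap for a natural
problem. If every job has two permitted machines and some pairs of jobs may not
share a machine, then the total load has a 2-approximation, but no deterministic
truthful $m^{1-\eps}$-approximation. A polynomial gap holds for every
$\ell_p$ norm with $p<\infty$.
\end{abstract}

\section{Introduction}
A scheduler that buys processing time from independent providers has to rely on
what they say about their machines. It then faces two difficulties: good
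schedules are hard to compute, and the providers may lie. A basic question,
going back to Nisan and Ronen~\cite{NR}, is whether these difficulties can be
overcome together whenever each can be overcome separately.

\vspace{10pt}
{\bf Mechanism design} handles the second difficulty with payments. Archer and
Tardos~\cite{AT} studied \emph{one-parameter agents}, whose only secret is their
cost per unit of work. For such agents, suitable payments exist precisely when
the allocation is \emph{monotone}, meaning that a machine never receives less
work by reporting a higher speed. Related machines became the main test case for
whether monotonicity limits approximation, and for the standard objectives it
turned out not to. We show that with side constraints it does.

\paragraph{Problem definition}
An \emph{instance} consists of $m$ machines, jobs of positive sizes, and a
description of the \emph{admissible} schedules. All of this is public, and
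admissibility can be tested in polynomial time. Machine $i$ has a private speed
$s_i>0$. Its \emph{work} $w_i$ is the total size of its jobs, its \emph{load} is
$w_i/s_i$, and its profit is its payment minus its load. We either maximize the
smallest load (the \emph{cover}), or minimize the largest load (the
\emph{makespan}) or the $\ell_p$ norm of the loads. The optimal value is denoted
by $\OPT$. Approximation ratios are at least 1, and for randomized algorithms
they refer to the expected value. An \emph{efficient polynomial time
approximation scheme} (EPTAS) achieves ratio $1+\eps$ in time $f(1/\eps)$ times
a fixed polynomial in the input size. It is an FPTAS if $f$ is a polynomial.

A mechanism receives an instance and reported speeds, and returns an admissible
schedule and payments. A deterministic mechanism is \emph{truthful} if a true
report maximizes the profit of each machine, whatever the others report. A
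randomized mechanism is \emph{universally truthful} if this holds for every
outcome of its coins, and \emph{truthful in expectation} if it holds for the
expected profit. Finally, suppose that the speeds are drawn independently from
a known prior. A mechanism is \emph{Bayesian incentive compatible} (BIC) if a
true report maximizes the expected profit when the other speeds are drawn from
the prior and reported truthfully. Each of these notions implies the next.

\paragraph{Previous results}
Epstein and van Stee~\cite{ES} introduced covering for selfish machines, without
side constraints. They gave monotone approximation schemes for constant $m$, and
remarked that a constant ratio for arbitrary $m$ seemed hard to obtain.
Dhangwatnotai et al.~\cite{DDDR} found approximation schemes for arbitrary $m$
that are truthful in expectation. Deterministic schemes were then given by
Christodoulou and Kov\'acs~\cite{CK} for the makespan, and by Epstein, Levin and
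van Stee~\cite{ELS} for the cover, the makespan and the $\ell_p$ norms. Hence
side constraints are necessary for gaps like ours.

For agents with many parameters, gaps between efficient algorithms and efficient
truthful mechanisms are known~\cite{PSS,Dob}. Babaioff, Dobzinski and
Ron~\cite{BDR} obtained a gap, based on the hardness of TFNP, for a specially
designed objective in a single-crossing domain. Such domains are more general
than the linear costs considered here.

The closest earlier work is that of Chawla, Immorlica and Lucier~\cite{CIL}. They
consider transformations that can access an algorithm and its feasibility
constraint only as a black box. Such transformations must lose a polynomial
factor for welfare if they are truthful in expectation, and for the expected
makespan if they are BIC. Pass and Seth~\cite{PS} extended the welfare result to
transformations that know the constraint, assuming one-way functions. These
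results leave room for mechanisms designed for the problem at hand. Whether some
one-parameter problem has an actual gap is described in~\cite{CIL} as an
important open problem, and Roughgarden~\cite{Rou} asks for a natural example.

In the Bayesian setting there is no gap for expected welfare, by the reduction
of Hartline and Lucier~\cite{HL}. For other objectives, the reduction of Cai,
Daskalakis and Weinberg~\cite{CDW} needs an algorithm for a different problem,
in which a virtual welfare term is added to the objective.

\paragraph{Our results}
All our lower bounds apply to mechanisms that see the whole instance. They are
purely computational, since an optimal truthful mechanism always exists
(Lemma~\ref{lem:opt}).

In Section~\ref{sec:cover} we construct a covering problem that has an EPTAS for
arbitrary speeds. Under a standard lattice assumption, deterministic truthful
polynomial-time mechanisms have ratio $2^{m^{\Omega(1)}}$ on it, and BIC
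mechanisms lose a factor $\Omega(m^{1-\delta})$. So for the cover, unlike
welfare, even the weakest of the four incentive requirements is computationally
expensive. We also show that a loss of $m+1$ always suffices for priors of the
kind we use. Section~\ref{sec:makespan} carries the exponential gap over to the
makespan.

The constraints in these results are built for the purpose. In
Section~\ref{sec:conflicts} we turn to a natural problem, scheduling with
conflicts and two permitted machines per job. Classical rounding approximates
the $\ell_p$ norm within $2+\eps$, and within 2 for $p=1$. We prove that for
every fixed $p<\infty$, a deterministic monotone
$m^{(1-\eps)/p}$-approximation would imply $\mathrm{P}=\mathrm{NP}$. We do not
know whether this problem has a gap for randomized mechanisms, or for
$p=\infty$.

Finally, Section~\ref{sec:two} shows that if only two speeds can occur, then
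$\mathrm{P}\ne\mathrm{NP}$ already gives an exponential gap for deterministic
covering.

\paragraph{Monotonicity}
The lower bounds use incentives only through the following standard fact. Let
$w(s)$ be the work of a machine that reports $s$, averaged over whatever the
incentive requirement averages over. Adding the incentive constraints of two
speeds $s<s'$ gives $(1/s-1/s')(w(s')-w(s))\geq0$, and so $w(s)\leq w(s')$.

\paragraph{The lattice assumption}
In the \emph{short integer solution} problem (SIS), we are given $N$ independent
uniform vectors $a'_1,\dots,a'_N\in\Z_q^r$. We must find a nonzero $x\in\Z^N$
with $\|x\|_2\leq\beta$ and $\sum_u x_ua'_u=0$ in $\Z_q^r$. Let $N$, $\beta$ and
a prime $q\geq r\beta$ be efficiently computable, polynomially bounded functions
of $r$. The \emph{SIS assumption} states that for all such parameters, every
randomized polynomial-time algorithm succeeds with probability $r^{-\omega(1)}$.
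If it fails, then the shortest independent vectors problem can be approximated
within a polynomial factor in randomized polynomial time, on all lattices of
infinitely many dimensions. This is Ajtai's theorem~\cite{Ajt}, with the
parameters of~\cite{MR,GPV}.

\section{Covering with side constraints}
\label{sec:cover}

We first check, in Section~\ref{sec:opt}, that incentives alone cost nothing.
Section~\ref{sec:inst} defines the instances and Section~\ref{sec:eptas} gives
the approximation scheme. The lower bound is proved in Section~\ref{sec:lower},
and a nearly matching mechanism follows in Section~\ref{sec:upper}. The main
result is the following.

\begin{theorem}
\label{th:cover}
For every $\delta\in(0,1)$ there are $\gamma>0$ and a class of instances, each
with a prior that has at most two speeds per machine, with the following
properties.
\begin{enumerate}
\item Machine covering has an EPTAS on this class, for arbitrary speeds.
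\item Under the SIS assumption, for every polynomial-time BIC mechanism there
are instances with arbitrarily large $m$ on which its cover $C$ satisfies
\[
\Pr\left[C\leq 2^{-m^\gamma}\OPT\right]\geq 1-m^{\delta-1}
\qquad\mbox{and}\qquad
\E[C]\leq 2m^{\delta-1}\,\E[\OPT].
\]
Here the randomness is that of the speeds and of the mechanism.
\end{enumerate}
\end{theorem}

In particular, deterministic truthful mechanisms have ratio at least
$2^{m^\gamma}$, and mechanisms that are truthful in expectation have ratio at
least $m^{1-\delta}/2$.

The idea is as follows. A good schedule must name a set $M$ of machines. A hash
of $M$ selects a few of its members to receive very large jobs, and all other
members have to be slow. An ordinary algorithm picks $M$ among the slow machines
and accepts whatever the hash selects. This sends very large jobs to slow
machines, which a monotone algorithm can do only rarely. To steer the hash
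towards fast machines, it would have to solve SIS.

\subsection{The optimum is monotone}
\label{sec:opt}

Breaking ties in a fixed order, as in~\cite{AT,ES}, works under any side
constraints.

\begin{lemma}
\label{lem:opt}
Fix an order of the admissible schedules. For the cover, the makespan and every
$\ell_p$ norm, returning the first optimal schedule is monotone.
\end{lemma}
\begin{proof}
Let $s'$ be obtained from $s$ by raising $s_i$. Let $y$ and $y'$ be returned for
$s$ and $s'$, and suppose that $w_i(y')<w_i(y)$.

For the $\ell_p$ norm with $p<\infty$, passing from $s$ to $s'$ reduces the
$p$th power of the norm strictly more for $y$ than for $y'$. As $y$ is optimal
for $s$, it is strictly better than $y'$ for $s'$, a contradiction.

For the cover $C(\cdot,\cdot)$, let $L=\min_{j\neq i}w_j(y)/s_j$. We have
$C(y,s')\leq C(y',s')\leq w_i(y')/s'_i<w_i(y)/s'_i$, so $C(y,s')=L$. Therefore
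\[
L=C(y,s')\leq C(y',s')\leq C(y',s)\leq C(y,s)\leq L.
\]
Both schedules are thus optimal for both speed vectors, and the fixed order
gives $y=y'$, a contradiction. The makespan reduces to the cover by taking
reciprocals of all works and speeds, with $1/0=\infty$.
\end{proof}

\subsection{The instances}
\label{sec:inst}

Fix an integer $c\geq7/\delta$. For an integer $r\geq2$, let $q$ be the smallest
prime that is at least $r^3$, and let $H$ be the smallest power of two that is
at least $r^c$. Put
\[
D=r\lceil\log_2q\rceil,\qquad K=r^2,\qquad \lambda=1+1/r,\qquad
Q=\lambda^K\geq2^r.
\]
Let $g_1,\dots,g_D\in\Z_q^r$ be the vectors $2^te_j$, where $e_j$ is a unit
vector and $0\leq t<\lceil\log_2q\rceil$. By writing its coordinates in binary,
we can express any vector of $\Z_q^r$ as $\sum_d\sigma_dg_d$ with
$\sigma_d\in\{0,1\}$.

For each $d\in\{1,\dots,D\}$ and $\sigma\in\{0,1\}$ there is a \emph{group}
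$U_{d,\sigma}$ of $2KH$ machines. For $u\in U_{d,\sigma}$ let
$g(u)=\sigma g_d$. The union $U$ of the groups has $N=4DKH$ machines. There are
two further machines, called $0$ and $*$, so $m=N+2$. An instance is specified
by $r$ and by one vector $a_u\in\Z_q^r$ for every $u\in U$.

A \emph{plan} consists of an integer $0\leq k\leq K$ and sets $M,G\subseteq U$
such that
\begin{itemize}
\item[(P1)] $M$ contains exactly $k$ machines of every group;
\item[(P2)] $|G|\leq(K-k+1)D$;
\item[(P3)] if $k\geq1$, then $R=M\cap G$ contains exactly one machine of
$U_{d,0}\cup U_{d,1}$ for every $d$, and
\begin{equation}
\label{eq:hash}
\sum_{u\in M}a_u=\sum_{u\in R}g(u)\quad\mbox{in }\Z_q^r.
\end{equation}
\end{itemize}
The plan prescribes the works
\[
w_0=\lambda^k,\qquad
w_u=\begin{cases}
1&\mbox{if }u\in M\setminus G,\\
Q&\mbox{if }u\in U\setminus(M\cup G),\\
NQ&\mbox{if }u\in G.
\end{cases}
\]

We turn plans into schedules as follows. Machine $0$ has $K+1$ jobs of its own,
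of sizes $\lambda^0,\dots,\lambda^K$. Each $u\in U$ has four jobs of its own, of
sizes $1,Q,NQ,NQ$. They stand for $u$ being in $M$ only, in neither set, in $G$
only, and in both sets. In the schedule of a plan, each machine of $U\cup\{0\}$
receives the one job that describes its state. The remaining jobs go to $*$,
together with an extra job of size $rY$, where $Y$ is the total size of all the
other jobs in the instance. These are the only admissible schedules.

A schedule determines its plan, so admissibility is easy to test. The instance
has size polynomial in $r$. The work of $*$ always lies in $[rY,(r+1)Y]$, so it
varies by a factor of at most $\lambda$ between admissible schedules.

\subsection{An approximation scheme which is not monotone}
\label{sec:eptas}

The algorithm is shown in Figure~\ref{fig:alg}. It runs in polynomial time.
Step~3 is possible because $|U\setminus M|\geq2DK\geq(K+1)D$, and every
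candidate satisfies (P1)--(P3) by construction.

\begin{figure}[ht]
\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
Input: an instance and the speeds. Ties between speeds are broken arbitrarily.

\smallskip
For $k=0,\dots,K$, build a candidate plan $(k,M,G)$.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item Let $M$ consist of the $k$ slowest machines of every group.
\item If $k=0$, let $R=\emptyset$. Otherwise write
$\sum_{u\in M}a_u=\sum_d\sigma_dg_d$ with $\sigma_d\in\{0,1\}$, and form $R$ by
taking one machine of $M\cap U_{d,\sigma_d}$ for every $d$.
\item Let $G$ consist of $R$ and the $(K-k+1)D-|R|$ fastest machines of
$U\setminus M$.
\end{enumerate}
Return the best candidate.
\end{minipage}}
\end{center}
\caption{\label{fig:alg}A $(1+1/r)$-approximation}
\end{figure}

\begin{lemma}
\label{lem:approx}
If some plan gives load at least $T$ to every machine of $U\cup\{0\}$, then some
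candidate gives load at least $T/\lambda$ to all these machines.
\end{lemma}
\begin{proof}
Let the plan be $(k^*,M^*,G^*)$, and consider the candidate $(k,M,G)$ with
$k=\max\{k^*-1,0\}$. Machine $0$ loses a factor of at most $\lambda$. We show
that every machine of $U$ has load at least $T$.

By (P1) and (P3), every group contains at least $k$ machines of
$M^*\setminus G^*$. These have work 1 in the given plan, so they satisfy
$1/s_u\geq T$. The same then holds for the $k$ slowest machines of the group.
Thus all machines of $M$ have load at least $T$.

Call $u\in U$ \emph{demanding} if $Q/s_u<T$. A machine outside $M$ has work at
least $Q$, so it remains to consider demanding machines. They all belong to
$G^*$. Hence they satisfy $NQ/s_u\geq T$, and their number is at most
\[
(K-k^*+1)D\leq(K-k+1)D-|R|.
\]
Here we used $|R|\leq D$ if $k^*\geq1$, and $R=\emptyset$ if $k^*=0$. Demanding
machines lie outside $M$ and are faster than all other machines of $U$. Step~3
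therefore puts all of them into $G$, where they get work $NQ$.
\end{proof}

Machine $*$ also loses a factor of at most $\lambda$, so the algorithm has ratio
$1+1/r$. Given $\eps$, we run it if $r\geq1/\eps$. Otherwise we enumerate all
plans, of which there are at most $(K+1)4^N\leq2^{\mathrm{poly}(1/\eps)}$. This
proves the first part of Theorem~\ref{th:cover}.

\subsection{The lower bound}
\label{sec:lower}

In the prior, each machine of $U$ independently has speed $1/Q$ with probability
$1/H$, and speed 1 otherwise. Let $Z$ be the set of machines of speed $1/Q$,
which we call \emph{slow}. Machines $0$ and $*$ have speed 1.

\begin{claim}
\label{cl:opt}
On every instance, $\OPT\leq Q$, with equality with probability
$1-r^{-\omega(1)}$. Moreover, a plan with cover greater than 1 has $k\geq1$ and
$M\setminus G\subseteq Z$.
\end{claim}
\begin{proof}
Machine $0$ has load at most $Q$. The number of slow machines in a group has
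mean $2K$. By the Chernoff bound, with probability at least $1-2De^{-K/4}$ every
group has at least $K$ of them. In that case the candidate with $k=K$ has
$M\subseteq Z$, and all its loads are at least $Q$. For the last statement, note
that machine $0$ has load 1 if $k=0$, and that a machine of $M\setminus G$ has
load 1 unless it is slow.
\end{proof}

Now consider a possibly randomized algorithm that outputs a plan $(k,M,G)$ with
cover $C$. If it is the allocation rule of a BIC mechanism, then on every
instance
\begin{equation}
\label{eq:mono}
\E[w_u\mid u\in Z]\leq\E[w_u\mid u\notin Z]\qquad\mbox{for all }u\in U.
\end{equation}
The next two lemmas show that $G$ must usually avoid $Z$, and that an efficient
algorithm cannot combine this with a cover above 1.

\begin{lemma}
\label{lem:incentive}
If (\ref{eq:mono}) holds on an instance, then
$\Pr[G\cap Z\neq\emptyset]\leq3KD/H$ on that instance.
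\end{lemma}
\begin{proof}
By (P2), the total work on $U$ is at most $(K+1)D\cdot NQ+NQ\leq3KD\cdot NQ$.
By (\ref{eq:mono}), $\E[w_u\mid u\in Z]\leq\E[w_u]$. Since every machine of $G$
has work $NQ$, we get
\[
NQ\cdot\Pr[G\cap Z\neq\emptyset]\leq\E\Big[\sum_{u\in Z}w_u\Big]
=\frac1H\sum_{u\in U}\E[w_u\mid u\in Z]\leq\frac{3KD\cdot NQ}{H}.\qedhere
\]
\end{proof}

The following proof hides a shift in a random hash key. This device, like the
use of binary digits in (\ref{eq:hash}), comes from constructions of
correlation-intractable hash functions; see Peikert and Shiehian~\cite{PeS}.

\begin{lemma}
\label{lem:sis}
Let the vectors $a_u$ be uniform, and independent of each other and of $Z$.
Under the SIS assumption, every polynomial-time algorithm satisfies
$\Pr[C>1\mbox{ and }G\cap Z=\emptyset]=r^{-\omega(1)}$.
\end{lemma}
\begin{proof}
We use the algorithm to solve SIS with $\beta=r^2$; note that $q\geq r\beta$.
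Given uniform vectors $(a'_u)_{u\in U}$, draw $Z$ from the prior and set
\[
a_u=\begin{cases}a'_u&\mbox{if }u\in Z,\\ a'_u+g(u)&\mbox{if }u\notin Z.\end{cases}
\]
For every fixed $Z$ the vectors $a_u$ are uniform and independent. So the
instance and the speeds have exactly the distribution in the statement. Run the
algorithm on them, and output the indicator vector $x$ of $M$.

Suppose that $C>1$ and $G\cap Z=\emptyset$. By Claim~\ref{cl:opt}, $k\geq1$ and
$M\setminus G\subseteq Z$. It follows that $M\setminus Z=M\cap G=R$. By
(\ref{eq:hash}),
\[
\sum_{u\in M}a'_u=\sum_{u\in M}a_u-\sum_{u\in R}g(u)=0.
\]
Furthermore $0<\|x\|_2=\sqrt{2Dk}\leq\sqrt{2DK}\leq r^2$ for large $r$. Thus $x$
solves SIS whenever the event in the lemma occurs.
\end{proof}

Consider a polynomial-time algorithm that satisfies (\ref{eq:mono}) on every
instance. For a random instance, Claim~\ref{cl:opt} and the two lemmas give
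\begin{equation}
\label{eq:final}
\Pr[C>1\mbox{ or }\OPT\neq Q]\leq\frac{3KD}{H}+r^{-\omega(1)}
\leq\frac{4KD}{H}=\frac{16K^2D^2}{N}\leq\frac{r^7}{m}\leq m^{\delta-1}
\end{equation}
for all large $r$. Here we used $K^2D^2=O(r^6\log^2r)$ and
$m\geq r^c\geq r^{7/\delta}$. By averaging, for every large $r$ there is a fixed
instance on which the probability is at most $m^{\delta-1}$.

For large $r$ we have $m\leq r^{c+4}$, so $Q\geq2^r\geq2^{m^\gamma}$ with
$\gamma=1/(c+4)$. This gives the first inequality of Theorem~\ref{th:cover}. The
second follows for large $r$ from $\E[C]\leq1+m^{\delta-1}Q$ and
$\E[\OPT]\geq(1-m^{\delta-1})Q$. The proof of Theorem~\ref{th:cover} is
complete.

\subsection{A nearly matching mechanism}
\label{sec:upper}

For priors with two speeds per machine, the factor $m^{1-\delta}$ is essentially
the worst possible.

\begin{theorem}
\label{th:upper}
Let $\A$ be a deterministic polynomial-time $\rho$-approximation for covering on
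some class of instances. For every efficiently samplable product prior with at
most two known speeds per machine, there is a polynomial-time BIC mechanism with
ratio $(m+1)\rho$.
\end{theorem}
\begin{proof}
Let $s_i^-\leq s_i^+$ be the possible speeds of machine $i$. The mechanism
chooses one of $m+1$ branches uniformly at random. In the main branch it runs
$\A$ on the reports, which gives the ratio. In branch $i$ it draws fresh speeds
for the other machines from the prior, and runs $\A$ on them twice, with $s_i^-$
and with $s_i^+$. Let $w^-$ and $w^+$ be the works of $i$ in these two
schedules. If $i$ reported $s_i^+$, the schedule that gives $i$ more work is
returned, and otherwise the other one. In all branches, every machine $j$ is
paid $1/s_j^-$ per unit of work.

Suppose that $i$ changes its report from $s_i^-$ to $s_i^+$. Its expected work
changes by $\E[w^+-w^-]$ in the main branch and by $\E|w^+-w^-|$ in branch $i$.
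The other branches ignore its report. So its expected work does not decrease. A
machine of speed $s_i^-$ has profit 0 for both reports. A machine of speed
$s_i^+$ earns $1/s_i^--1/s_i^+\geq0$ per unit of work, and therefore does best
by reporting $s_i^+$.
\end{proof}

\section{Makespan with side constraints}
\label{sec:makespan}

Taking reciprocals exchanges the cover and the makespan. It preserves the
monotonicity of works, though not that of expected works, so here we need
universal truthfulness.

\begin{theorem}
\label{th:makespan}
There are $\gamma>0$ and a class of instances on which the makespan has an EPTAS
for arbitrary speeds, while under the SIS assumption every universally truthful
polynomial-time mechanism has ratio at least $2^{m^\gamma-1}$ for infinitely
many $m$.
\end{theorem}
\begin{proof}
Take the instances of Section~\ref{sec:inst} with $\delta=1/2$. Replace the size
of every job except the extra one by its reciprocal. Let $Y'$ be the new total
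size of these jobs, and give the extra job size $rY'$. The plans are unchanged.
On $U\cup\{0\}$, the loads of a plan under speeds $s_i$ are now the reciprocals
of its loads in the covering instance under speeds $1/s_i$.

Build the candidates of Figure~\ref{fig:alg} for the speeds $1/s_i$. By
Lemma~\ref{lem:approx} with $T=1/\OPT$, one of them has loads at most
$\lambda\OPT$ on $U\cup\{0\}$. The same bound holds on $*$, whose work varies by
a factor of at most $\lambda$. We obtain an EPTAS as before.

For the lower bound, draw $Z$ as in Section~\ref{sec:lower}. Give speed $Q$ to
the machines of $Z$, speed $Q(r+1)Y'$ to $*$, and speed 1 to all others. Here
the load of $*$ is never above that of machine $0$, and in the covering instance
it is never below it. So the makespan of each plan is the reciprocal of its
cover in Section~\ref{sec:lower}.

Fix the coins of a universally truthful mechanism. Adding $u$ to $Z$ makes $u$
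faster, so its work does not decrease. Hence its work under the same plan in the
covering instance does not increase. The chosen plans therefore satisfy
(\ref{eq:mono}), and (\ref{eq:final}) applies. For every large $r$ we get an
instance on which the makespan is at least $Q\cdot\OPT$ with probability at
least $1/2$. For some fixed $Z$, the expected makespan is then at least
$Q\cdot\OPT/2$.
\end{proof}

\section{Scheduling with conflicts}
\label{sec:conflicts}

We now combine two familiar restrictions. Every job has at most two
\emph{permitted} machines, and certain pairs of jobs are in \emph{conflict}, as
in~\cite{BJW}. A schedule is admissible if every job is on a permitted machine
and no two conflicting jobs share a machine. These conditions form a 2-SAT
formula, so an admissible schedule can be found in polynomial time if there is
one. We assume that there is.

\begin{theorem}
\label{th:conflicts}
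Fix $1\leq p<\infty$ and $\eps\in(0,1)$, and consider minimizing the $\ell_p$
norm of the loads in this model.
\begin{enumerate}
\item There is a polynomial-time $(2+\eps)$-approximation, and a 2-approximation
for $p=1$.
\item Unless $\mathrm{P}=\mathrm{NP}$, no deterministic monotone polynomial-time
algorithm has ratio $m^{(1-\eps)/p}$. This holds even with two speeds and three
job sizes, all of them integers bounded by a polynomial in $m$.
\end{enumerate}
\end{theorem}

For $p=1$ the objective is the total cost of the agents, which is the objective
of the VCG mechanism.

\subsection{An algorithm which is not monotone}

We use the standard rounding for weighted 2-SAT~\cite{GP,HMNT}. Introduce a
variable $x_{ji}\geq0$ for job $j$ and machine $i$, fixed to 0 if $i$ is not
permitted for $j$. Require $\sum_ix_{ji}=1$ for every job, and
$x_{ji}+x_{j'i}\leq1$ for every machine $i$ and conflicting jobs $j,j'$. Minimize
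the norm of the fractional loads over this polytope. For $p=1$ this is a linear
program. For $p>1$ it is a convex program, and a feasible point within a factor
$1+\eps/2$ of its optimum can be found in polynomial time.

Let $y$ be any admissible schedule. If $x_{ji}>1/2$ for some $i$, assign $j$ to
$i$. Otherwise $x_{ji}=1/2$ on both permitted machines, and we assign $j$ as in
$y$. Every job goes to a machine with $x_{ji}\geq1/2$, so each load is at most
twice the fractional load. If two conflicting jobs met on machine $i$, both
would have value exactly $1/2$ there. Both would then have been assigned as in
$y$, which is impossible. This proves the first part of
Theorem~\ref{th:conflicts}.

\subsection{Schedules and independent sets}

Consider a graph with vertex set $V$, where $n=|V|\geq2$, and let $P=4n^2$. We
create one machine for each vertex and a machine $0$, so $m=n+1$. The jobs are
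as follows.
\begin{itemize}
\item For each $v\in V$, job $J_v$ has size $P$ and is permitted on $v$ and $0$.
Jobs $J_u$ and $J_v$ are in conflict if $u$ and $v$ are adjacent.
\item For each ordered pair of distinct vertices $v,i$, job $A_{vi}$ has size 2
and is permitted on $v$ and $i$, and job $B_{vi}$ has size 1 and is permitted on
$i$ and $0$. The jobs $J_v,A_{vi},B_{vi}$ are pairwise in conflict.
\end{itemize}

\begin{claim}
\label{cl:work}
Admissible schedules correspond bijectively to independent sets $S$, where
$S=\{v:J_v\mbox{ is on machine }0\}$. The work of machine $i\in V$ is
\[
w_i=\begin{cases}
P+2n-2-|S|&\mbox{if }i\notin S,\\
4n-3-|S|&\mbox{if }i\in S.
\end{cases}
\]
In particular, $P\leq w_i\leq2P$ if $i\notin S$, and $w_i<4n\leq P$ if $i\in S$.
\end{claim}
\begin{proof}
The conflicts among the jobs $J_v$ say exactly that $S$ is independent. If $J_v$
is on $v$, then $A_{vi}$ must be on $i$, and so $B_{vi}$ must be on $0$. If $J_v$
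is on $0$, then $B_{vi}$ must be on $i$, and so $A_{vi}$ must be on $v$. Both
placements respect the conflicts within the triple.

Thus each vertex $v\neq i$ contributes 1 to $w_i$ if $v\in S$ and 2 otherwise,
for a total of $2(n-1)-|S\setminus\{i\}|$. In addition, machine $i$ holds $J_i$
if $i\notin S$, and the $n-1$ jobs $A_{iv}$ if $i\in S$.
\end{proof}

\subsection{A monotone algorithm finds a large independent set}

Let $W$ be the total size of all jobs. Every machine will be \emph{slow}
(speed 1) or \emph{fast} (speed $W$), and machine $0$ is always fast. Fix a
deterministic monotone algorithm with ratio $\rho$ on this instance. For
$Z\subseteq V$, let $S(Z)$ be the independent set that it returns when $Z$ is
the set of slow machines.

The small jobs have little effect on the objective. Their purpose is to let the
monotonicity of a single machine control the size of the whole set $S(Z)$.

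\begin{lemma}
\label{lem:step}
If $i\in Z\setminus S(Z)$, then $|S(Z\setminus\{i\})|\leq|S(Z)|$.
\end{lemma}
\begin{proof}
Let $S=S(Z)$ and $S'=S(Z\setminus\{i\})$. When $i$ becomes fast, its work stays
at least $P+2n-2-|S|\geq P$. By Claim~\ref{cl:work}, this forces $i\notin S'$.
Its new work is then $P+2n-2-|S'|$, and so $|S'|\leq|S|$.
\end{proof}

\begin{lemma}
\label{lem:descent}
Let $\alpha=\max\{1,|S(V)|\}$. Every independent set $I$ satisfies
$|I|\leq(1+(4\rho)^p)\,\alpha$.
\end{lemma}
\begin{proof}
Start with $Z=V$. As long as some $i\in Z$ lies neither in $I$ nor in $S(Z)$,
remove it from $Z$. Let $Z$ now denote the final set, and let $S=S(Z)$. Then
\[
I\subseteq Z\subseteq I\cup S,
\]
and $|S|\leq\alpha$ by Lemma~\ref{lem:step}.

We compare two schedules at these final speeds. In the schedule of the
algorithm, the machines of $I\setminus S$ are slow and have work at least $P$.
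Its cost is therefore at least $P\,|I\setminus S|^{1/p}$.

In the schedule that corresponds to $I$, the machines of $Z\setminus I$ have load
at most $2P$, and there are at most $|S|\leq\alpha$ of them. The loads on $I$ sum
to at most $4n^2=P$, and the loads on the fast machines sum to at most 1. By the
triangle inequality,
\[
\OPT\leq2P\alpha^{1/p}+P+1\leq4P\alpha^{1/p}.
\]
Hence $|I\setminus S|\leq(4\rho)^p\alpha$. Adding $|I\cap S|\leq\alpha$ proves
the lemma.
\end{proof}

The process in this proof depends on $I$, but it is needed only in the analysis.
The reduction runs the algorithm once, with $Z=V$, and outputs $S(V)$, or a
single vertex if $S(V)$ is empty. If $\rho=m^{(1-\eps)/p}$, then for large $n$
this approximates the maximum independent set within
\[
1+4^p(n+1)^{1-\eps}\leq n^{1-\eps/2}.
\]
Zuckerman~\cite{Zuc} proved that approximation within $n^{1-\eta}$ is NP-hard for
every $\eta>0$. This completes the proof of Theorem~\ref{th:conflicts}.

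The process makes cheap the part of the cost that the two schedules have in
common, so that the guarantee applies to the part where they differ. Guarantees
of a similar form appear in the study of stable instances~\cite{BL} and of
certified algorithms for independent sets~\cite{ABC}.

\section{Covering with two speeds}
\label{sec:two}

The scheme in Theorem~\ref{th:cover} handles arbitrary speeds. If algorithms and
mechanisms alike only have to handle two speeds, which are given with the
instance, then a short argument gives a deterministic gap without the lattice
assumption. As in~\cite{CIL}, it moves along a path of reports on which the works
of many agents are tied together.

\begin{theorem}
\label{th:two}
There is a class of instances with two possible speeds on which covering has an
FPTAS, but no deterministic monotone polynomial-time algorithm has ratio less
than $2^{(m-1)/2}$ unless $\mathrm{P}=\mathrm{NP}$.
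\end{theorem}
\begin{proof}
An instance is given by a Boolean formula with $d\geq1$ variables. Let $Q=2^d$.
There is a machine for each of the $2d$ literals, and a machine $*$. The possible
speeds are $1/Q^2$ (slow) and 1 (fast). The admissible works of the literals are
of three types:
\begin{itemize}
\item[(a)] $Q^2$ on a set of fewer than $d$ literals, and 1 on the others;
\item[(b)] $Q$ on all literals;
\item[(c)] $Q^2$ on the true literals of a satisfying assignment, and $Q+1$ on
the false ones.
\end{itemize}
As in Section~\ref{sec:inst}, each literal has its own job of each of the four
sizes and receives one of them. Machine $*$ receives the remaining jobs and an
extra job of size $Q^4$, so its load is never below that of a literal.

Let $F$ be the set of fast literals. If $1\leq|F|<d$, or if $F$ is the set of
true literals of a satisfying assignment, we use type (a) or (c) with work $Q^2$
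on $F$. The cover is $Q^2$, which is optimal. In all other cases we use type (b).
If $F=\emptyset$, the three types have covers $Q^2$, $Q^3$ and $(Q+1)Q^2$.
Otherwise $|F|\geq d$, and $F$ contains a false literal of every satisfying
assignment, so the covers are $1$, $Q$ and $Q+1$. The ratio is thus at most
$1+1/Q$. For $\eps<1/Q$ we enumerate all $O(Q^2)$ admissible schedules instead.
This gives an FPTAS.

Now take a monotone algorithm with ratio less than $Q=2^{(m-1)/2}$, and suppose
that the formula is satisfiable. Keep $*$ fast, and let $F$ be the set of true
literals of a satisfying assignment. Then $\OPT=Q^2$, so the output has type (c).
Make the other literals fast one at a time. If the output before a step has type
(c), then the literal that speeds up has work at least $Q+1$, and monotonicity
excludes type (b) after the step. Type (a) is excluded as well, because its cover
is 1 while $\OPT\geq Q$. So the output still has type (c) when all machines are
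fast. A single run on these speeds therefore decides satisfiability.
\end{proof}

\end{document}
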